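# Sogge, Strichartz and resolvent estimates on polyhedra in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^p$ resolvent estimates of a space of constant curvature transfer to polyhedral spaces with edges and corners of any codimension. Consequently, every compact Euclidean, spherical or hyperbolic polyhedron satisfies Sogge's spectral cluster bounds, the uniform Sobolev inequality and the Strichartz estimates of a smooth closed manifold. Every polyhedral cone satisfies the global Euclidean estimates. The Keel–Tao endpoints are included. The result for cones applies to the $N$-particle Aharonov–Bohm Hamiltonian for every $N$.

## 1. Introduction

### 1.1 Setting

Let $\mathbb M$ be the simply connected space of dimension $n\ge2$ and curvature $\kappa\in\{0,\pm1\}$. A *cell* is a finite intersection of closed half-spaces of $\mathbb M$ with nonempty interior. A *polyhedral complex* $X$ is obtained from finitely many cells by identifying faces isometrically, in such a way that each cell embeds in $X$. We call $X$ a *cone* if $\kappa=0$, all cells are cones with vertex $0$, and the identifications are linear.

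Faces of codimension one are called *walls*. On each wall we impose one of the following on the traces $u_1,\dots,u_l$ from the adjacent cells:

- they all vanish;
- no condition;
- $\omega_1u_1=\dots=\omega_lu_l$, for given constants with $|\omega_i|=1$.

Let $\mathcal V(X)$ be the space of cellwise $H^1$ functions satisfying these conditions. Let $H=H_X\ge0$ be the self-adjoint operator of the form $Q(u,v)=\int\nabla u\cdot\nabla\bar v$ on $\mathcal V(X)$.

This includes the Dirichlet, Neumann and mixed Laplacians on polyhedral domains, convex or not, and the Laplacians of triangulated cone-manifolds. It also includes the Friedrichs extension of the Aharonov–Bohm (anyon) Hamiltonian
$$\sum_{j=1}^N\Big(-i\nabla_j+\alpha\sum_{k\ne j}\frac{(x_j-x_k)^\perp}{|x_j-x_k|^2}\Big)^2\quad\text{on }L^2(\mathbb R^{2N}).\tag{1.1}$$
To see this, cut $\mathbb R^{2N}$ along the hyperplanes on which a coordinate of some $x_j-x_k$ vanishes. On each cell the vector potential is the gradient of a branch of $\alpha\sum_{j<k}\arg(x_j-x_k)$, and these branches differ by constants across walls. The diagonals have codimension two, hence zero capacity. So (1.1) is gauge equivalent to $H_X$ for a cone $X$.

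### 1.2 Results

Put $q_c=\frac{2(n+1)}{n-1}$ and
$$\sigma(q)=\max\Big\{\tfrac{n-1}2\big(\tfrac12-\tfrac1q\big),\ n\big(\tfrac12-\tfrac1q\big)-\tfrac12\Big\}.$$
Let $p\ge2$ and $2\le q<\infty$. The pair $(p,q)$ is *Schrödinger admissible* if $\frac2p+\frac nq=\frac n2$. It is *wave admissible* if $p<\infty$ and $\frac2p+\frac{n-1}q\le\frac{n-1}2$. In that case we set $\gamma=n(\frac12-\frac1q)-\frac1p$.

**Theorem 1.** *Let $X$ be a compact polyhedral complex.*

(a) *For $2\le q\le\infty$ and $\lambda\ge1$,*
$$\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt H)\|_{2\to q}\le C\lambda^{\sigma(q)}.$$

(b) *For finite $q\in[q_c,\frac{2n}{n-2}]$ and $\operatorname{Im}\sqrt z\ge1$,*
$$\|(H-z)^{-1}\|_{q'\to q}\le C|z|^{n(\frac12-\frac1q)-1}.\tag{1.2}$$

(c) *For wave admissible pairs,*
$$\|e^{-it\sqrt H}f\|_{L^p([0,1];L^q)}\le C\|(1+H)^{\gamma/2}f\|_2.$$

(d) *For Schrödinger admissible pairs,*
$$\|e^{-itH}f\|_{L^p([0,1];L^q)}\le C\|(1+H)^{1/(2p)}f\|_2.$$

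**Theorem 2.** *Let $X$ be a cone.*

(a) *For the same $q$ as above, (1.2) holds for all $z\notin[0,\infty)$. For $q_c\le q\le\infty$ and $0<\epsilon\le\lambda$,*
$$\|\mathbf 1_{[\lambda,\lambda+\epsilon]}(\sqrt H)\|_{2\to q}\le C\epsilon^{1/2}\lambda^{\sigma(q)}.$$

(b) *For wave admissible pairs, $\|e^{-it\sqrt H}f\|_{L^p(\mathbb R;L^q)}\le C\|H^{\gamma/2}f\|_2$.*

(c) *For Schrödinger admissible pairs $(p,q)$ and $(\tilde p,\tilde q)$,*
$$\Big\|e^{-itH}f+\int_{s<t}e^{-i(t-s)H}F(s)\,ds\Big\|_{L^p(\mathbb R;L^q)}\le C\big(\|f\|_2+\|F\|_{L^{\tilde p'}(\mathbb R;L^{\tilde q'})}\big).$$

**Theorem 3.** *Let $n\ge3$, and let $H$ be the Dirichlet Laplacian outside a compact star-shaped polyhedron in $\mathbb R^n$. Then $\|e^{-itH}f\|_{L^p(\mathbb R;L^q)}\le C\|f\|_2$ for all Schrödinger admissible pairs with $p>2$.*

The constants depend on the space and the exponents. We do not claim pointwise dispersive estimates.

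### 1.3 Previous results and what is new

On smooth closed manifolds, Theorem 1(a) is due to Sogge [So1], (b) to [DKS, FS], and (d) to [BGT1], while (c) is classical. On domains with curved boundary, (a) and (c) can fail [SS, Iv].

In the flat two-dimensional case much is known, through explicit diffraction kernels.

- Ford [Fo] and Blair–Ford–Herr–Marzuola [BFHM] treated the Schrödinger equation on flat cones and polygons.
- Blair–Ford–Marzuola proved the wave estimates [BFM1] and the cluster estimates [BFM2].
- Zhang [Zh] obtained the resolvent kernel, the spectral measure and half-wave dispersion on flat cones.
- Exterior polygons are treated in [BMW], and several fixed Aharonov–Bohm poles in [YZ].

In higher dimensions, the estimates of Zhang–Zheng [ZZ] and Jia–Zhang [JZ] concern cones with smooth cross-section. Near general corners there are theorems on the propagation of singularities [MVW]. Gao–Zhang–Zheng [GZZ] treated (1.1) for $N=2$ and left $N\ge3$ open.

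To my knowledge, Theorems 1–3 are new for $n\ge3$, apart from cases that reduce to known ones by products or reflections. They are new already for a general tetrahedron or trihedral angle. Theorem 2 settles the Strichartz and uniform resolvent estimates for (1.1) for all $N$.

### 1.4 Method

We use no diffraction kernels. A cutoff depending only on the angular variable identifies part of a cone with part of a less singular cone. Its commutator with $H$ is controlled by a smoothing estimate with half an angular derivative. We bound the constant in that estimate by the *square root* of the unknown resolvent norm $K_X$. This gives
$$K_X\lesssim K_{X'}+\sqrt{K_XK_{X'}}$$
with $X'$ less singular than $X$, and we induct.

Half-angular smoothing on $\mathbb R^n$ goes back to Hoshiro and Sugimoto; see also [BPST]. Hassell–Tao–Wunsch [HTW] used it to prove Strichartz estimates, and gluing by smoothing estimates is due to Staffilani–Tataru [ST]. An arctangent of the dilation generator is used for $L^2$ angular smoothing in [Qi, §E.4]. The additional ingredients here are the $L^q$ boundedness of this multiplier on singular cones, its curved version, and the induction.

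## 2. The transference theorem

Inner products are linear in the first argument. Write $\hat F(\tau)=(2\pi)^{-1/2}\int e^{it\tau}F(t)\,dt$. Let $b(\tau)\ge0$ and $z(\tau)$ be Borel functions such that, on $\{b>0\}$, we have $\operatorname{Im}z>0$ and $b/\operatorname{Im}z$ is bounded. Define a bounded operator on $L^2(\mathbb R\times X)$ by
$$\widehat{T_XF}(\tau)=b(\tau)(H_X-z(\tau))^{-1}\hat F(\tau).$$
Fix two pairs $(p_i,q_i)\in[2,\infty]\times[2,\infty)$ and a number $\delta\ge0$. For $F\in L^2$ put
$$N_i(F)=\|F\|_{L_t^{p_i'}L_x^{q_i'}}+\delta\|F\|_{L^2_{t,x}},\qquad K_X=\max_{i,j}\ \sup_{N_i(F),\,N_j(G)\le1}|\langle T_XF,G\rangle|.$$
We also allow the time variable to be absent. Then $T_X=(H_X-z)^{-1}$, and all integrals in $\tau$ below are omitted. The same definitions apply to smooth manifolds.

**Theorem 4.** (i) *If $X$ is a cone, then $K_X\le CK_{\mathbb R^n}$.*

(ii) *Let $X$ be a compact complex, and let $\Sigma$ be a closed manifold of the same dimension and constant curvature. Suppose that for some $\lambda\ge1$,*
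$$\lambda^2+\operatorname{Re}z\le10\lambda\operatorname{Im}z\quad\text{on }\{b>0\}.\tag{2.1}$$
*Then $C^{-1}K_\Sigma\le K_X\le CK_\Sigma$.*

*The constants do not depend on $b,z,\delta,\lambda$.*

Such a $\Sigma$ always exists; for $\kappa=-1$ this is a theorem of Borel. The case $\delta=0$ follows by letting $\delta\to0$ with $F,G$ fixed. So in the proof we assume $\delta>0$, and then **every $K_X$ is finite**. We write $N$ for either norm $N_i$.

### A gluing identity

Suppose an open set $U\subset X$ is identified with an open set in $X'$, by a cellwise isometry respecting the wall conditions. Let $\chi$ be a real cutoff supported in $U$, and put
$$u=(H_X-z)^{-1}\hat F,\qquad v=(H_{X'}-\bar z)^{-1}\hat G.$$
Assume $\chi u\in\mathcal V(X')$ and $\chi v\in\mathcal V(X)$. Test the equation for $v$ against $\chi u$, test the equation for $u$ against $\chi v$, and subtract. This gives
$$\langle\chi T_XF,G\rangle=\langle T_{X'}\chi F,G\rangle+\int b\,\mathcal B(u,v)\,d\tau,\tag{2.2}$$
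where
$$\mathcal B(u,v)=\int_U\nabla\chi\cdot(u\nabla\bar v-\bar v\nabla u).$$

If $(H-z)u=f$ and $\pm\operatorname{Im}z>0$, then
$$|\operatorname{Im}z|\,\|u\|^2=\mp\operatorname{Im}\langle f,u\rangle,\qquad Q(u,u)=\operatorname{Re}\langle f,u\rangle+\operatorname{Re}z\,\|u\|^2.\tag{2.3}$$
Set $|||u|||^2=\lambda\|u\|^2+\lambda^{-1}\|\nabla u\|^2$. Under (2.1), for $z$ or $\bar z$, we get
$$|||u|||^2\le\lambda^{-1}\operatorname{Re}\langle f,u\rangle\mp10\operatorname{Im}\langle f,u\rangle.$$
Integrating against $b$, the functions in (2.2) satisfy
$$\int b\,|||u|||^2d\tau\le11K_XN(F)^2,\qquad\int b\,|||v|||^2d\tau\le11K_{X'}N(G)^2.\tag{2.4}$$

**Lemma 5.** *Assume (2.1). Let $U_j\subset X$ be open sets with bounded overlap, each identified with an open set in a space $X_j$. Let $0\le\chi_j\le1$ be uniformly Lipschitz and compactly supported in $U_j$, and suppose the sets $\{\chi_j=1\}$ cover $X$. Then $K_X\lesssim K_*:=\sup_jK_{X_j}$.*

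*Proof.* Split $G=\sum G_j$ into disjointly supported pieces with $\chi_jG_j=G_j$. All exponents in $N$ are at most $2$, so Minkowski's inequality gives
$$\sum N(\chi_jF)^2\lesssim N(F)^2,\qquad \sum N(G_j)^2\lesssim N(G)^2.$$
Apply (2.2) to each $G_j$, and use $|\mathcal B(u,v)|\lesssim|||u|||_{U_j}|||v|||$. Summing with Cauchy–Schwarz and (2.4) gives $K_X\lesssim K_*+\sqrt{K_XK_*}$. Since $K_X<\infty$, the lemma follows. ∎

### The heat semigroup

The map $u\mapsto u/\max(1,|u|)$ preserves the wall conditions and does not increase the energy. Hence $e^{-tH}$ is a contraction on every $L^q$ [Ou, Ch. 2]. Nash's inequality holds on each cell, so Nash's argument [Ou, Ch. 6] gives
$$\|e^{-tH}\|_{q\to\tilde q}\lesssim t^{-\frac n2(\frac1q-\frac1{\tilde q})},\qquad1\le q\le\tilde q\le\infty.\tag{2.5}$$
This holds for all $t>0$ on a cone, and for $t\le1$ on a compact complex.

## 3. A positive commutator that is bounded on $L^q$

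### 3.1 Models

Let $\mathcal C$ be a cone of dimension $m$, with $1\le m\le n$, and let $k=n-m$. Identify $\mathbb R^n$ with $T_o\mathbb M$. Replace each half-space defining a cell of $\mathbb R^k\times\mathcal C$ by the half-space of $\mathbb M$ tangent to it at $o$. We call the resulting complex $X=[\mathbb R^k\times\mathcal C]_\kappa$ a *model*. Each point of a polyhedral complex has a neighbourhood identified with a ball in the model of its tangent cone.

Let $m\ge2$, and let $Y$ be the unit sphere of $\mathcal C$. Let $L$ be the operator of the energy form on $Y$ with the induced wall conditions. The cells of $Y$ are connected and Lipschitz. So $L$ has discrete spectrum, and the functions in $\ker L$ are constant on each cell. As above, $e^{-tL}$ is a contraction on every $L^q(Y)$. Put
$$\Pi=\text{the orthogonal projection onto }\ker L,\qquad\mu=\sqrt L+m.$$
On $\ker\Pi$ we have $\mu\lesssim\sqrt L$.

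Let $B\subset\mathbb M$ be the totally geodesic subspace tangent to $\mathbb R^k$, with $B=\{\pm o\}$ if $\kappa=1$ and $k=0$. Let $r$ be the distance to $B$. In Fermi coordinates the metric of $X$ is
$$\operatorname{cs}^2r\;g_B+dr^2+\operatorname{sn}^2r\;g_Y,$$
where $(\operatorname{sn}r,\operatorname{cs}r)$ is $(r,1)$, $(\sin r,\cos r)$ or $(\sinh r,\cosh r)$. Thus $X\setminus\{r=0\}$ is a warped product $W\times Y$. The base $W$ is an open half-space in dimension $k+1$ and does not depend on $Y$.

The set $\{r=0\}$ has codimension at least two, so it is removable for $H^1$. Therefore $\mathcal V(X)$ consists of the $u\in L^2$ for which
$$Q(u,u)=\int_W\Big(\|\nabla_Wu\|_{L^2(Y)}^2+\operatorname{sn}^{-2}r\,\|L^{1/2}u\|^2_{L^2(Y)}\Big)\operatorname{sn}^{m-1}r\;dW\tag{3.1}$$
is finite. In particular $\Pi$ commutes with $H$. Define
$$A=(\operatorname{sn}r)^{-1}\mu^{1/2}.$$

### 3.2 The flat multiplier

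On $L^2(\mathcal C)$ let $D=-i(r\partial_r+m/2)$. It commutes with $\mu$. Set
$$M=\arctan(D/\mu).$$
This operator is self-adjoint and has norm at most $\pi/2$.

**Lemma 6.** *The operator $M$ is bounded on $L^q(\mathcal C)$ for $1<q<\infty$, and $r^{\pm1}Mr^{\mp1}$ is bounded on $L^2(\mathcal C)$. Moreover $M$ is bounded on $\mathcal V(\mathcal C)\cap\ker\Pi$, and on this space*
$$\operatorname{Im}Q_{\mathcal C}(u,Mu)\ge c\,\|r^{-1}\mu^{1/2}u\|^2.\tag{3.2}$$

*Proof.* The unitary map $u\mapsto w(s,y)=e^{ms/2}u(e^s,y)$ turns $D$ into $-i\partial_s$ on $L^2(\mathbb R\times Y)$.

We first show that $M$ is bounded on $L^q(\mathbb R\times Y)$. By Mikhlin's theorem, $|D|$ has a bounded $H^\infty$ calculus on every sector about $\mathbb R_+$. By subordination,
$$\|e^{-h\mu}\|_{q\to q}\le e^{-mh}\qquad(h>0,\ 1\le q\le\infty).\tag{3.3}$$
For $1<q<\infty$, the generator of a symmetric contraction semigroup has a bounded $H^\infty$ calculus on $L^q$, on some sector of half-angle less than $\pi/2$ [Co]. This applies to $\mu$. Two resolvent-commuting operators with bounded $H^\infty$ calculi on $L^q$ have a bounded joint calculus on any product of larger sectors [LLM]. The function $\arctan(\zeta_1/\zeta_2)$ is bounded and holomorphic when the two half-angles sum to less than $\pi/2$. Since the Hilbert transform is bounded, so is $M=\operatorname{sgn}(D)\arctan(|D|/\mu)$.

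Next, $\arctan(\xi/\mu)=\int_0^\infty e^{-h\mu}\sin(h\xi)\,dh/h$. Hence
$$e^{\theta s}Me^{-\theta s}w(s)=\frac1{2i}\,\mathrm{p.v.}\!\int e^{-\theta h}e^{-|h|\mu}w(s+h)\,\frac{dh}h.\tag{3.4}$$
For $|\theta|\le m/2$, (3.3) shows that this differs from $M$ by an operator of norm at most
$$\int|e^{-\theta h}-1|\,e^{-m|h|}\,\frac{dh}{|h|}<\infty.$$
The choice $\theta=m/q-m/2$ gives boundedness on $L^q(\mathcal C)$. The choices $\theta=\pm1$, $q=2$ give the weighted bounds.

For the remaining claims we work in one eigenspace $L=\ell>0$. Put $\nu^2=\ell+(m-2)^2/4$ and $v=e^{-s}w$. Then $u$ has finite energy exactly when $v\in H^1(\mathbb R)$, and
$$\|u/r\|=\|v\|,\qquad Q_{\mathcal C}(u,u)=\int(|v'|^2+\nu^2|v|^2)\,ds.$$
By (3.4), $M$ acts on $v$ as the Fourier multiplier $\arctan((\xi-i)/\mu)$. This is bounded uniformly in $\mu\ge2$, so $M$ is bounded in the energy norm. With $\mathcal F$ the unitary Fourier transform diagonalizing $D$,
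$$\operatorname{Im}Q_{\mathcal C}(u,Mu)=\int(\xi^2+\nu^2)\operatorname{Im}\arctan\frac{\xi+i}\mu\;|\mathcal Fv|^2\,d\xi.$$
Finally,
$$\operatorname{Im}\arctan\frac{\xi+i}{\mu}=\frac14\log\frac{\xi^2+(\mu+1)^2}{\xi^2+(\mu-1)^2}\ge\frac{\mu}{\xi^2+(\mu+1)^2}.$$
Since $\mu+1\lesssim\nu$ uniformly over the positive eigenvalues, (3.2) follows. ∎

### 3.3 All curvatures

**Lemma 7.** *Let $X$ be a model with $m\ge2$, and let $\lambda\ge1$. There is a self-adjoint operator $\mathcal M$ with $\|\mathcal M\|_{2\to2}\le\pi/2$, bounded on $L^q(X)$ for $1<q<\infty$, with the following property. If $u\in\mathcal V(X)$ and $\Pi u=0$, then $\mathcal Mu\in\mathcal V(X)$ and*
$$c\|Au\|^2\le\operatorname{Im}Q(u,\mathcal Mu)+C|\kappa|\,|||u|||^2.\tag{3.5}$$
*The constants in (3.5) and the $L^q$ bounds are independent of $\lambda$.*

*Proof.* If $\kappa=0$, take $\mathcal M=M$. The extra term $\langle\nabla_Bu,M\nabla_Bu\rangle$ is real, so (3.5) follows from (3.2).

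Let $\kappa=\pm1$. Fix a probability density $\rho\in C_c^\infty(\mathbb R)$, and put $\rho_\lambda(\alpha)=\lambda^{-1}\rho(\alpha/\lambda)$. On the product $B\times\mathcal C$ define
$$\bar M=\int e^{i\alpha r^2}Me^{-i\alpha r^2}\rho_\lambda(\alpha)\,d\alpha.$$
This operator inherits the $L^q$ bounds of $M$, and it commutes with $L$ and $\nabla_B$. Conjugating it by $e^{i\beta r^2}$ translates $\rho_\lambda$ by $\beta$. Hence $\|[e^{i\beta r^2},\bar M]\|\lesssim|\beta|/\lambda$. By Fourier inversion,
$$\|[V(r^2),\bar M]\|_{2\to2}\le C_V\lambda^{-1}\qquad(V\in C_c^\infty(\mathbb R)).\tag{3.6}$$

Let $J^2=(\operatorname{sn}r/r)^{m-1}\operatorname{cs}^kr$ be the ratio of the volume densities of $X$ and $B\times\mathcal C$. Choose $\psi\in C_c^\infty([0,1))$ with $0\le\psi\le1$ and $\psi=1$ on $[0,\frac12]$. The map $Su=\psi(r)Ju$ is a contraction from $L^2(X)$ to $L^2(B\times\mathcal C)$, and $S^*w=\psi J^{-1}w$. Set
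$$\mathcal M=S^*\bar MS,\qquad\tilde u=Su,\qquad w=\bar M\tilde u.$$
The asserted operator bounds follow at once. By Lemma 6, including the bound for $rMr^{-1}$, the function $w$ has finite energy. Hence $\mathcal Mu\in\mathcal V(X)$.

Choose real $V_1,V_2\in C_c^\infty(\mathbb R)$ such that $V_1(r^2)=\operatorname{cs}^{-2}r$ and $V_2(r^2)=\operatorname{sn}^{-2}r-r^{-2}$ for $r\le1$. With $Q_{\mathcal C}$ now also integrated over $B$, we have
$$Q(u,\mathcal Mu)=Q_{\mathcal C}(\tilde u,w)+\langle V_1\nabla_B\tilde u,\bar M\nabla_B\tilde u\rangle+\langle V_2L^{1/2}\tilde u,\bar ML^{1/2}\tilde u\rangle+E,$$
where
$$E=\int_{B\times\mathcal C}\big(J^2(\psi/J)'\,u_r\bar w-(\psi J)'\,u\bar w_r\big).$$
Since $(\psi J)'=O(r)$, integrating the last term by parts gives $|E|\lesssim(\|u\|+\|\nabla u\|)\|w\|\lesssim|||u|||^2$. By (3.6), the two middle terms have imaginary part $O(\lambda^{-1}\|\nabla u\|^2)$.

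For the first term, put $u_\alpha=e^{-i\alpha r^2}\tilde u$. Direct expansion gives
$$Q_{\mathcal C}(\tilde u,e^{i\alpha r^2}Mu_\alpha)=Q_{\mathcal C}(u_\alpha,Mu_\alpha)+4\alpha\langle Du_\alpha,Mu_\alpha\rangle+4\alpha^2\langle r^2u_\alpha,Mu_\alpha\rangle.$$
By (3.2), the first summand has imaginary part at least $c\|r^{-1}\mu^{1/2}\tilde u\|^2$. The second is real, because $D$ and $M$ commute. The third has imaginary part $2\alpha^2\partial_\alpha\langle Mu_\alpha,u_\alpha\rangle$. After an integration by parts in $\alpha$, its average against $\rho_\lambda$ is $O(\lambda\|u\|^2)$.

This proves (3.5) for the part of $\|Au\|^2$ where $r\le\frac12$. The remaining part is at most
$$C\|(\operatorname{sn}r)^{-1}\mu u\|\,\|u\|\lesssim\|\nabla u\|\,\|u\|\le|||u|||^2.\qquad∎$$

**Corollary 8.** *Let $X$ be a model with $m\ge2$. If $\kappa\ne0$, assume (2.1). Let $\Pi F=0$, and let $u=(H-z)^{-1}\hat F$ or $u=(H-\bar z)^{-1}\hat F$. Then*
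$$\int b\,\|Au\|^2\,d\tau\lesssim K_XN(F)^2.$$

*Proof.* In the first case, (2.3) gives
$$\operatorname{Im}Q(u,\mathcal Mu)=\operatorname{Im}\langle\hat F,\mathcal Mu\rangle+\operatorname{Im}z\,\langle u,\mathcal Mu\rangle\le\operatorname{Im}\langle(\mathcal M-\tfrac\pi2)\hat F,u\rangle.$$
The integral of the right side against $b$ is $\operatorname{Im}\langle(\mathcal M-\frac\pi2)F,T_XF\rangle$. This is at most $CK_XN(F)^2$, because $N(\mathcal MF)\lesssim N(F)$. Now apply (3.5), and also (2.4) if $\kappa\ne0$. In the second case use $\mathcal M+\frac\pi2$ and $T_X^*$. ∎

## 4. Proof of Theorem 4

Assume (2.1) if $\kappa\ne0$. We prove by induction on $m$ that
$$K_X\lesssim K_{\mathbb M}\quad\text{for every model }X=[\mathbb R^{n-m}\times\mathcal C]_\kappa.\tag{4.1}$$

**The case $m=1$.** The cells are half-spaces or copies of $\mathbb M$. At a wall with $l$ adjacent half-spaces, the vector of traces is required to lie in a fixed subspace of $\mathbb C^l$. A constant unitary change of basis turns $H$ into a direct sum of Dirichlet and Neumann half-space Laplacians. Odd and even reflection give (4.1).

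Now let $m\ge2$.

**Step 1: the zero modes.** Let $e_1,\dots,e_d$ be an orthonormal basis of $\ker L$. These functions are bounded, so $\Pi$ is bounded on $L^q(Y)$. By (3.1), $H$ acts on functions $h\otimes e_i$ exactly as the Laplacian of $\mathbb M$ acts on functions independent of the variable in $S^{m-1}$. Hence
$$|\langle T_X\Pi F,G\rangle|\lesssim K_{\mathbb M}N(F)N(G).$$
It remains to treat $F$ with $\Pi F=0$.

**Step 2: angular charts.** Fix $y\in Y$. The tangent cone $\mathcal C_y$ of $\mathcal C$ at $y$ has cells $\sigma+\mathbb Ry$, where $\sigma$ runs over the cells containing $y$. It splits as $\mathbb Ry\times\mathcal C'$ with $\dim\mathcal C'=m-1$. So
$$X'=[\mathbb R^k\times\mathcal C_y]_\kappa=[\mathbb R^{k+1}\times\mathcal C']_\kappa$$
satisfies $K_{X'}\lesssim K_{\mathbb M}$ by the induction hypothesis.

We apply Section 3 to $X'$ using the *first* of these two splittings. Thus $X'\setminus\{r=0\}=W\times Y'$, with the same $W$ as for $X$. We denote the associated operators by $L',\Pi',\mu',A'$.

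Take a ball $O$ about $y$ in $Y$, of radius less than $\pi/2$, that meets only faces containing $y$. It is identified with a ball in $Y'$. Let $\chi$ be a smooth function of the distance to $y$, supported in $O$ and equal to $1$ near $y$. Finitely many sets $\{\chi=1\}$ cover $Y$. Splitting $G$ accordingly, we may assume $\chi G=G$.

Let $\iota$ be the reflection of the factor $\mathbb Ry$. On $X'$ put $\tilde G=G-G\circ\iota$. The reflection preserves each cell of $Y'$ and moves $O$ off itself. Therefore
$$\Pi'\tilde G=0,\qquad\chi\tilde G=G,\qquad N(\tilde G)\le2N(G).$$

**Step 3: the commutator.** For $\phi\in\mathcal V(Y)$ and $\phi'\in\mathcal V(Y')$ let
$$\mathcal B_Y(\phi,\phi')=\int_O\nabla\chi\cdot(\phi\nabla\bar\phi'-\bar\phi'\nabla\phi).$$
Every wall meeting $O$ is totally geodesic and contains $y$. So $\nabla\chi$ is tangent to the walls, and we can integrate by parts on each cell without boundary terms. Moving the derivative to either factor gives
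$$|\mathcal B_Y(\phi,\phi')|\lesssim\|\phi\|\,\|\mu'\phi'\|,\qquad|\mathcal B_Y(\phi,\phi')|\lesssim\|\mu\phi\|\,\|\phi'\|.$$
By the three lines theorem,
$$|\mathcal B_Y(\phi,\phi')|\lesssim\|\mu^{1/2}\phi\|\,\|\mu'^{1/2}\phi'\|.\tag{4.2}$$

**Step 4: absorption.** Let $u=(H_X-z)^{-1}\hat F$ and $v=(H_{X'}-\bar z)^{-1}\widehat{\tilde G}$. Then $\Pi u=0$ and $\Pi'v=0$. On each fibre,
$$\|L'^{1/2}\chi u\|\lesssim\|\mu u\|\lesssim\|L^{1/2}u\|.$$
So $\chi u\in\mathcal V(X')$ by (3.1). Likewise $\chi v\in\mathcal V(X)$. Thus (2.2) applies:
$$\langle T_XF,G\rangle=\langle T_{X'}\chi F,\tilde G\rangle+\int b\,\mathcal B(u,v)\,d\tau.$$
Since $\chi$ depends only on the angular variable, (4.2) gives
$$|\mathcal B(u,v)|=\Big|\int_W\mathcal B_Y(u,v)\operatorname{sn}^{m-3}r\,dW\Big|\lesssim\|Au\|\,\|A'v\|.$$
Corollary 8, applied on both $X$ and $X'$, now yields
$$|\langle T_XF,G\rangle|\lesssim\big(K_{X'}+\sqrt{K_XK_{X'}}\big)N(F)N(G).$$
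Sum over the charts and add Step 1. We obtain $K_X\lesssim K_{\mathbb M}+\sqrt{K_XK_{\mathbb M}}$. Since $K_X<\infty$, this proves (4.1), and hence part (i).

For part (ii), we use Lemma 5 three times. Covering $X$ by finitely many balls from models gives $K_X\lesssim K_{\mathbb M}$. Covering $\mathbb M$, with bounded overlap, by equal balls small enough to embed in $\Sigma$ gives $K_{\mathbb M}\lesssim K_\Sigma$. Covering $\Sigma$ by balls that embed in the interior of a cell gives $K_\Sigma\lesssim K_X$. ∎

## 5. Proofs of Theorems 1 and 2

Let $Z=\mathbb R^n$ if $X$ is a cone, and $Z=\Sigma$ if $X$ is compact.

### 5.1 Resolvents and spectral clusters

Estimate (1.2) holds on $\mathbb R^n$ for all $z\notin[0,\infty)$ [KRS], and on $\Sigma$ for $\operatorname{Im}\sqrt z\ge1$ [DKS, FS]. See [FS] for both statements including $n=2$.

Apply Theorem 4 without the time variable and with $\delta=0$. On a cone this gives (1.2) for $\operatorname{Im}z>0$. The remaining $z$ follow by adjoints and continuity.

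In the compact case write $z=(\lambda+i\eta)^2$ with $\eta\ge1$. If $\lambda\ge1$, then (2.1) holds, and $\lambda\le-1$ follows by adjoints. If $|\lambda|\le1$, then $|s-z|\gtrsim s+\eta^2$ for all $s\ge0$. The Gagliardo–Nirenberg inequality on the cells then gives
$$\|(H-z)^{-1}\|_{q'\to q}\lesssim\|(H+\eta^2)^{-1/2}\|^2_{2\to q}\lesssim\eta^{2n(\frac12-\frac1q)-2}.$$
This completes the proof of (1.2).

For $0<\epsilon\le\lambda$, the spectral theorem gives
$$\mathbf 1_{[\lambda,\lambda+\epsilon]}(\sqrt H)\le C\lambda\epsilon\operatorname{Im}\big(H-(\lambda+i\epsilon)^2\big)^{-1}.$$
Take $\epsilon=1$ in the compact case. By (1.2) with $q=q_c$, the squared $L^2\to L^{q_c}$ norm of this projection is at most $C\epsilon\lambda^{1-2/(n+1)}=C\epsilon\lambda^{2\sigma(q_c)}$. For $q>q_c$, use (2.5) with $t=\lambda^{-2}$. For $q<q_c$ in Theorem 1(a), interpolate with $L^2$.

### 5.2 The Schrödinger equation on cones

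Take $b=1$, $z=\tau+i\epsilon$ and $\delta=0$. Then
$$T_XF(t)=i\int_{s<t}e^{-\epsilon(t-s)}e^{-i(t-s)H}F(s)\,ds.$$
The function $e^{-\epsilon|t-s|}$ is an average of the functions $e^{i\omega(t-s)}$ against a probability measure. So the Euclidean retarded estimates [KT] give $K_{\mathbb R^n}\le C$ uniformly in $\epsilon$, for any two admissible pairs.

Apply Theorem 4(i), and let $\epsilon\to0$ for $F,G$ compactly supported in time. This proves the retarded estimate. Adding its adjoint and using $TT^*$ proves the homogeneous estimate. This is Theorem 2(c).

### 5.3 The remaining Strichartz estimates

Let $P=H^{a/2}$, with $a=1$ for the wave equation and $a=2$ for the Schrödinger equation. We may assume $p<\infty$. Put $\gamma=n(\frac12-\frac1q)-\frac ap$, which vanishes when $a=2$. If $X$ is compact, let $\lambda\ge1$ and $\epsilon=\lambda^{a-1}$. If $X$ is a cone, let $a=1$ and $0<\epsilon\le\lambda$.

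Fix $0\le b_0\in C_c^\infty(\frac14,8)$ with $b_0=1$ on $[\frac12,5]$, and set
$$b=b_0(\tau/\lambda^a),\qquad\zeta=\tau+i\epsilon,\qquad z=\zeta^{2/a},\qquad\delta=\lambda^{-\gamma-a/2}.$$
Both exponent pairs are taken to be $(p,q)$. In the compact case (2.1) holds.

**The bound on $Z$.** Let $\beta\in C_c^\infty(0,\infty)$ be real and equal to $1$ on $[\frac18,16]$. On $Z$ we have the standard dispersive estimate
$$\|\beta(P/\lambda^a)^2e^{-itP}\|_{1\to\infty}\lesssim\lambda^n(1+\lambda^a|t|)^{-(n+a-2)/2},\qquad|t|\le c/\epsilon.$$
For $a=1$ it follows from the wave parametrix [So2, Ch. 4] and stationary phase. For $a=2$ see [BGT1].

By [KT], on intervals of length $c/\epsilon$ we get the homogeneous and retarded estimates, with constants $C\lambda^\gamma$ and $C\lambda^{2\gamma}$. Split $\mathbb R$ into such intervals $I_j$. The operator $\beta(P/\lambda^a)^2(P-\zeta)^{-1}$ is a retarded integral damped by $e^{-\epsilon(t-s)}$. Its block from $I_l$ to $I_j$ therefore has $L^{p'}L^{q'}\to L^pL^q$ norm $O(\lambda^{2\gamma}e^{-c|j-l|})$. By Young's inequality, the whole operator has norm $O(\lambda^{2\gamma})$.

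If $a=2$, then $T_Z=b(P-\zeta)^{-1}$. If $a=1$, then
$$T_Z=\frac b{2\zeta}\big((P-\zeta)^{-1}-(P+\zeta)^{-1}\big).$$
In both cases the scalar prefactor is a convolution in time whose kernel has $L^1$ norm $O(\lambda^{a-2})$. The contributions of $(1-\beta^2)(P-\zeta)^{-1}$ and $(P+\zeta)^{-1}$ to $T_Z$ have $L^2$ operator norm $O(\lambda^{-2})$. Theorem 4 therefore gives
$$K_X\lesssim K_Z\lesssim\lambda^{2\gamma+a-2}+\lambda^{-2}\delta^{-2}\lesssim\lambda^{2\gamma+a-2}.\tag{5.1}$$

**One frequency on $X$.** Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\phi\subset[-\frac12,\frac12]$. Let $f_\lambda=\mathbf 1_{[\lambda,2\lambda)}(\sqrt H)f$ and $u=\phi(\epsilon t)e^{-itP}f_\lambda$.

Then $\|u\|_{L^2_{t,x}}\lesssim\epsilon^{-1/2}\|f_\lambda\|$. The joint spectrum of $u$ lies in the set
$$\lambda^a\le P\le4\lambda^a,\qquad|\tau-P|\le\epsilon/2.$$
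We have $\operatorname{Im}T_X\ge0$ everywhere, and $\operatorname{Im}T_X\gtrsim\lambda^{a-2}/\epsilon$ on this set. By Cauchy–Schwarz and (5.1),
$$|\langle u,F\rangle|^2\lesssim\lambda^{2-a}\|f_\lambda\|^2\operatorname{Im}\langle T_XF,F\rangle\lesssim\lambda^{2\gamma}\|f_\lambda\|^2N(F)^2.$$

The pairing is unchanged if we replace $f_\lambda$ by $e^{H/\lambda^2}f_\lambda$ and $F$ by $F_1=b(i\partial_t)e^{-H/\lambda^2}F$. By (2.5) and Young's inequality in time,
$$\|F_1\|_{L^2}\lesssim\lambda^{a(\frac12-\frac1p)+n(\frac12-\frac1q)}\|F\|_{L^{p'}L^{q'}}=\delta^{-1}\|F\|_{L^{p'}L^{q'}}.$$
Hence $N(F_1)\lesssim\|F\|_{L^{p'}L^{q'}}$, and duality gives
$$\|\phi(\epsilon t)e^{-itP}f_\lambda\|_{L^pL^q}\lesssim\lambda^\gamma\|f_\lambda\|.\tag{5.2}$$

**Summation.** Suppose that, for dyadic $\lambda$, the function $u_\lambda$ has time frequencies in $[\lambda^a/2,5\lambda^a]$. Since $2\le p,q<\infty$, the $L^q$-valued Littlewood–Paley inequality in $t$ and Minkowski's inequality give
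$$\Big\|\sum u_\lambda\Big\|_{L^pL^q}^2\lesssim\sum\|u_\lambda\|_{L^pL^q}^2.\tag{5.3}$$

On a cone, take $f$ with compact spectral support in $(0,\infty)$. Combine (5.2) and (5.3) for one small $\epsilon$, and let $\epsilon\to0$. By density this proves Theorem 2(b).

On a compact complex, summing time translates of (5.2) gives
$$\|\phi(t)e^{-itP}f_\lambda\|_{L^pL^q}\lesssim\lambda^{\gamma+(a-1)/p}\|f_\lambda\|.$$
Apply (5.3) to the frequencies $\lambda\ge1$, and (2.5) to the part where $\sqrt H<1$. This proves Theorem 1(c) and (d). ∎

## 6. Proof of Theorem 3

We combine Theorem 2(c) with the local smoothing argument of [ST, BGT2, BMW]. Assume the obstacle is star-shaped about $0$. Let $\Omega$ be the exterior domain, one of its tangent cones (with vertex at $0$), or $\mathbb R^n$. In each case $t\Omega\subset\Omega$ for $t\ge1$. Let $\mathcal H^s$ be the Sobolev scale of the Dirichlet Laplacian $H$ on $\Omega$.

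**Local smoothing.** Put $\varphi=(1+|x|^2)^{1/2}$ and $\Gamma=\nabla\varphi\cdot\nabla+\frac12\Delta\varphi$. For $s\ge0$, the unitary operator $e^{-s\Gamma}$ on $L^2(\mathbb R^n)$ transports functions outward. So it preserves $H_0^1(\Omega)$. For $u\in D(H)$, convexity of the energy gives
$$\|\nabla e^{-s\Gamma}u\|^2-\|\nabla u\|^2\ge2\operatorname{Re}\langle Hu,e^{-s\Gamma}u-u\rangle.$$
A change of variables shows that the left side is differentiable in $s$ for every $u\in H^1$. Dividing by $s$ and letting $s\downarrow0$, we get
$$\int\nabla^2\varphi(\nabla u,\nabla\bar u)-\frac14\int\Delta^2\varphi\,|u|^2\le\operatorname{Re}\langle Hu,\Gamma u\rangle.$$
Here $\nabla^2\varphi>0$, and $\Delta^2\varphi<0$ because $n\ge3$.

For $u=e^{-itH}f$ with $f\in D(H^2)$, we have $\partial_t\langle\Gamma u,u\rangle=2i\operatorname{Re}\langle Hu,\Gamma u\rangle$. Skew-symmetry and interpolation give $|\langle\Gamma u,u\rangle|\lesssim\|u\|^2_{\mathcal H^{1/2}}$. Hence, for $\psi\in C_c^\infty(\mathbb R^n)$, the operator $\psi e^{-itH}$ maps $\mathcal H^{1/2}$ to $L^2(\mathbb R;\mathcal H^1)$. Applying $1+H$ to the solution shows that it also maps $\mathcal H^{-3/2}$ to $L^2(\mathbb R;\mathcal H^{-1})$. Interpolating,
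$$\|\psi e^{-itH}f\|_{L^2(\mathbb R;\mathcal H^{1/2})}\lesssim\|f\|_2.\tag{6.1}$$

**Gluing.** Cover the exterior domain by finitely many sets $\{\chi_j=1\}$. Here $\chi_0$ vanishes near the obstacle and equals $1$ near infinity, and we set $\Omega_0=\mathbb R^n$. Each other $\chi_j$ is a smooth cutoff supported in a ball where the domain agrees with a tangent cone $\Omega_j$. Take $\psi=1$ near $\operatorname{supp}\nabla\chi_j$.

As in (4.2), $\mathcal B$ is bounded on $\mathcal H^{1/2}\times\mathcal H_j^{1/2}$. For $u=e^{-itH}f$, Duhamel's formula reads
$$\chi_ju(t)=e^{-itH_j}\chi_jf+i\int_0^te^{-i(t-s)H_j}\psi g(s)\,ds,\qquad\langle g,v\rangle=\mathcal B(\psi u,v).$$
By (6.1), $\|g\|_{L^2\mathcal H_j^{-1/2}}\lesssim\|f\|_2$.

Theorem 2(c) and the dual of (6.1) on $\Omega_j$ show that $g\mapsto\int_{\mathbb R}e^{-i(t-s)H_j}\psi g(s)\,ds$ maps $L^2\mathcal H_j^{-1/2}$ to $L^pL^q$. Since $p>2$, the Christ–Kiselev lemma [CK] gives the same bound for $\int_0^t$. Theorem 2(c) also bounds the first term. Summing over $j$ completes the proof. ∎
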